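\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsrefs}
\usepackage{a4wide}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\pri}{\mathfrak{p}}
\newcommand{\qri}{\mathfrak{q}}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\gm}{\gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\lm}{\lambda}
\newcommand{\sg}{\sigma}
\newcommand{\Om}{\Omega}
\newcommand{\ot}{\otimes}
\newcommand{\per}{[\beta^{\pm1}]}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\colim}{\operatorname*{colim}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
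\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{convention}[theorem]{Convention}

\begin{document}
\title{The rank conjecture up to bounded index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 Let $X$ be a product of spheres, $k$ of which have odd dimension.  We
 show that every finite solvable group acting freely on $X$ has a
 subgroup of rank at most $k$ whose index is bounded in terms of the
 number of spheres alone.  There is no restriction on the primes
 involved, on the dimensions of the spheres, or on the action in
 homology.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec-intro}

Let $G$ be a finite group acting freely on a product $X$ of spheres of
positive dimension.  The \emph{$p$-rank} of $G$ is the largest $r$ for
which $G$ contains $(\Z/p)^r$, and the \emph{rank} of $G$ is the
largest of its $p$-ranks.  The rank conjecture predicts that the rank
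of $G$ is at most the number of spheres.  In this paper we prove that
for solvable $G$ the prediction is correct after passage to a subgroup
of bounded index, and that only the odd-dimensional spheres then need
to be counted.  The bound on the index depends only on the number of
spheres.

We first review what is known.  Suppose that $X$ has $k$ factors of
odd dimension and $l$ factors of even dimension.
\begin{itemize}
 \item[(a)] A torus acting on $X$ with finite stabilisers has
  dimension at most $k$.  This is due to Allday and
  Halperin~\cite{alha}, and is proved by rational homotopy theory.
 \item[(b)] The conjecture holds for one sphere by work of
  Smith~\cite{sm}, and for two spheres by work of Conner~\cite{co} and
  Heller~\cite{he}.
 \item[(c)] It holds for homologically trivial actions when the
  spheres have equal dimensions~\cites{ca,br}, or dimensions that are
  large compared with their differences~\cite{okya}.  Adem and
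  Browder~\cite{adbr} removed the homological hypothesis for equal
  dimensions, except when $p=2$ and the dimension is $1$, $3$ or $7$.
 \item[(d)] Hanke~\cite{ha} proved that the $p$-rank is at most $k$
  when $p>3\dim(X)$, by carrying the proof of~(a) over to tame
  homotopy theory.
 \item[(e)] VandeBogert~\cite{va} recently proved that the $2$-rank is
  at most $k+l$.  The same paper announces joint work with Walker,
  which bounds the $p$-rank by $(k+l)(p-1)/\log_2(p)$ for simplicial
  actions.
\end{itemize}
For a fixed odd prime $p$ and arbitrary dimensions, these results
leave room for a product of $k$ spheres to carry a free action of
$(\Z/p^N)^{k+1}$, with $k$ fixed and $N$ as large as we like.  Our
main task is to exclude this.  The argument uses only the cohomology
ring of $X$, so we work in the following generality.

\begin{definition}\label{defn-type}
 Fix $k\geq0$ and a list $e=(e_1,\ldots,e_l)$ of integers $e_j\geq2$.
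 Writing $E[-]$ for the exterior algebra over $\Z$, put
 \[ H=E[y_1,\ldots,y_k]\ot
      \Z[z_1,\ldots,z_l]/(z_1^{e_1},\ldots,z_l^{e_l}). \]
 This is a free abelian group of rank $b=2^ke_1\dotsb e_l$.  A
 \emph{grading} of $H$ assigns a positive odd degree to each $y_j$ and
 a positive even degree to each $z_j$.  A finite-dimensional CW
 complex $X$ has \emph{type} $(k,e)$ if its homology is finitely
 generated and the ring $H^*(X;\Z)$ is isomorphic to $H$ with some
 grading.
\end{definition}

An action of $G$ on such a complex will mean a $G$-CW structure.  This
includes smooth actions on closed manifolds.

\begin{theorem}\label{thm-index}
 For each type $(k,e)$ there is a constant $C$ with the following
 property.  Every finite solvable group that acts freely on a complex
 of type $(k,e)$ has a subgroup of index at most $C$ and rank at most
 $k$.
\end{theorem}

In particular, an abelian group acting freely has a subgroup of index
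at most $C$ that is generated by $k$ elements.  We deduce the theorem
from a statement about actions that need not be free.

\begin{theorem}\label{thm-fixed}
 For each type $(k,e)$ and each $r\geq k$ there is a constant $m_1$
 with the following property.  If $m=p^N$ is a prime power with
 $m\geq m_1$, and $(\Z/m)^r$ acts on a complex of type $(k,e)$, then
 some subgroup isomorphic to $(\Z/p)^{r-k}$ has a fixed point.
\end{theorem}

For $N=1$ this has the same shape as~(d), with a threshold that does
not involve $\dim(X)$.  What matters for Theorem~\ref{thm-index} is
that $p$ may be small, provided that $N$ is large.

\begin{example}
 A product of $k$ odd spheres and $l$ even spheres has type
 $(k,(2,\ldots,2))$.  Scalar multiplication and the antipodal maps give
 a free action of $(\Z/m)^k\times(\Z/2)^l$ on it, for every $m$.  Thus
 the number $k$ in Theorem~\ref{thm-index} cannot be lowered, and $C$
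 cannot in general be taken to be $1$.
\end{example}

\begin{example}
 Complex and quaternionic projective spaces and Stiefel manifolds are
 covered by Definition~\ref{defn-type}, as are all products of these
 with each other and with spheres.  The type of the manifold of
 unitary $k$-frames in $\mathbb{C}^n$ does not depend on $n$, so
 neither does the constant $C$.
\end{example}

\begin{remark}
 We do not prove the rank conjecture itself.  Our results say nothing
 new about an action of $(\Z/p)^r$, for a small odd prime $p$, that
 does not extend to a group of large exponent.  The proof is by
 contradiction, and gives no explicit values for $C$ or $m_1$.
\end{remark}

The underlying argument is that of Allday and Halperin: a model for
the Borel construction provides $k$ more equations than auxiliary
variables, and Krull's theorem provides solutions.  This needs rational
coefficients, which cannot see a single finite group.  However, a
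sequence of counterexamples with $m\to\infty$ gives an ultraproduct of
cochain algebras with coefficients in $\Z/m$, and this survives
rationalisation.

\subsection{Outline of the paper}

\begin{itemize}
 \item Section~\ref{sec-ultra} fixes conventions for algebras,
  filtrations and ultraproducts.
 \item In Section~\ref{sec-weights} we replace the varying degrees of
  the generators of $H$ by a single list of weights, and use these to
  filter the cochains.
 \item In Section~\ref{sec-eigen} we show how to discard the classes
  of degree one in the cohomology of $(\Z/m)^r$, using the eigenvalues
  of an automorphism.
 \item In Section~\ref{sec-models} we convert a filtered algebra into
  a system of polynomial equations, and in Section~\ref{sec-solve} we
  solve such systems.
 \item These ingredients are combined in Section~\ref{sec-borel},
  where Theorem~\ref{thm-fixed} is proved.
 \item Section~\ref{sec-groups} contains the group theory needed for
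  Theorem~\ref{thm-index}.
\end{itemize}

\section{Algebras and ultraproducts}
\label{sec-ultra}

\begin{convention}
 Complexes are graded cohomologically, and $\CD(\Lambda)$ denotes the
 derived $\infty$-category of a commutative ring $\Lambda$.  An
 \emph{algebra} in a symmetric monoidal $\infty$-category means a
 commutative algebra object in the sense of~\cite{lu}.  For example,
 $C^*(X;\Lambda)$ is an algebra in $\CD(\Lambda)$.  A \emph{cdga} is a
 strictly graded-commutative differential graded algebra, possibly
 unbounded.

 We write $\Lambda\per$ for the Laurent polynomial ring on a generator
 $\bt$ of degree $2$, with zero differential.  For
 $M\in\CD(\Lambda)$ we put $M\per=M\ot_\Lambda\Lambda\per$, so that
 $H^*(M\per)=H^*(M)\per$.
\end{convention}

\begin{definition}
 A \emph{filtered object} is a sequence
 $\dotsb\to R_{a-1}\to R_a\to\dotsb$ indexed by $a\in\Z$, and a
 \emph{filtered algebra} is an algebra for the Day convolution of such
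 sequences.  We call $a$ the \emph{weight}.  We write $R_\infty$ for
 the colimit and $\gr_aR$ for the cofibre of $R_{a-1}\to R_a$.  Both
 $R\mapsto R_\infty$ and $R\mapsto\gr R$ are symmetric monoidal and
 preserve colimits.  An unfiltered algebra $B$ is regarded as a
 filtered algebra that is $B$ in weights $a\geq0$ and zero in negative
 weights.
\end{definition}

Fix a nonprincipal ultrafilter $\CU$ on $\N$.  A statement holds for
\emph{almost all} $i$ if the set of $i$ for which it holds lies in
$\CU$.

\begin{construction}\label{cons-ultra}
 For a sequence $(M_i)$ of abelian groups, or of objects of $\CD(\Z)$,
 we put
 \[ U(M_i)=\Q\ot\colim_{I\in\CU}\prod_{i\in I}M_i. \]
 Products, filtered colimits and rationalisation are exact on abelian
 groups.  It follows that $H^jU(M_i)=U(H^jM_i)$, and $U$ preserves
 cofibre sequences and finite sums.

 Products and filtered colimits of algebras are computed on underlying
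 objects.  Thus $U$ takes a sequence of algebras in $\CD(\Z)$ to an
 algebra in $\CD(\Q)$.  Applied in each weight, it likewise takes
 filtered algebras to filtered algebras, and commutes with $\gr$.
\end{construction}

\begin{remark}\label{rem-nonzero}
 For a sequence of rings $\Lambda_i$, the ring $U(\Lambda_i)$ is zero
 if and only if there is a single integer $c>0$ that vanishes in
 almost all of the $\Lambda_i$.  In particular $U(\Z/m_i)\neq0$
 whenever $m_i\to\infty$, even if the $m_i$ are all powers of one
 prime.  Ultraproducts over varying primes have been used in homotopy
 theory by Barthel, Schlank and Stapleton~\cite{bss}.
\end{remark}

\section{Weights}
\label{sec-weights}

Fix a type $(k,e)$ and put $s=k+l$.  List the generators of $H$ as
$v_1,\ldots,v_s$, and let $\Om\subset\N^s$ be the finite set of
exponents $\al$ with $v^\al\neq0$.  These monomials form a basis of
$H$.  A grading of $H$ is a vector $n\in\Z_{>0}^s$, and $v^\al$ has
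degree $\al\cdot n$.

\begin{definition}\label{defn-weighting}
 A vector $w\in\Z_{>0}^s$ is a \emph{weighting} for $n$ if it satisfies
 the following conditions.
 \begin{itemize}
  \item[(a)] If $\al\in\Om$ and $\gm\in\N^s$ and
   $\al\cdot n\leq\gm\cdot n$, then $\al\cdot w\leq\gm\cdot w$.
  \item[(b)] If $\al,\al',\al''\in\Om$ and
   $\al\cdot w=(\al'+\al'')\cdot w$, then
   $\al\cdot n=(\al'+\al'')\cdot n$.
 \end{itemize}
 We call $\gm\cdot w$ the \emph{weight} of $v^\gm$, and put
 $W=\max\{\al\cdot w\mid\al\in\Om\}$.
\end{definition}

The next lemma is a qualitative relative of the rounding theorem of
Frank and Tardos~\cite{frta}.

\begin{lemma}\label{lem-weighting}
 For any sequence of gradings $n_i$, there is a vector $w$ that is a
 weighting for almost all of them.
\end{lemma}
\begin{proof}
 For $\al\in\Om$, let $\Gamma_\al$ be the set of $\gm\in\N^s$ such
 that $\al\cdot n_i\leq\gm\cdot n_i$ for almost all $i$.  By Dickson's
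 lemma, $\Gamma_\al$ has only finitely many minimal elements for the
 componentwise order.  We can therefore choose an index $j$ such that
 \begin{itemize}
  \item $\al\cdot n_j\leq\gm\cdot n_j$ whenever $\al\in\Om$ and $\gm$
   is minimal in $\Gamma_\al$;
  \item each equation $\al\cdot n=(\al'+\al'')\cdot n$ with
   $\al,\al',\al''\in\Om$ holds for $n=n_j$ if and only if it holds
   for almost all of the $n_i$.
 \end{itemize}
 Put $w=n_j$.  The second property gives condition~(b) for almost all
 $i$.  The first shows that $\al\cdot w\leq\gm\cdot w$ for every
 $\gm\in\Gamma_\al$.

 The conclusion of condition~(a) is automatic when $\gm\cdot w\geq W$,
 and this leaves only finitely many pairs $(\al,\gm)$.  For almost all
 $i$, each of these pairs satisfies $\al\cdot n_i\leq\gm\cdot n_i$ only
 if $\gm\in\Gamma_\al$.  Condition~(a) follows.
\end{proof}

\begin{construction}\label{cons-filtration}
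 Let $G$ be a finite group and let $X$ be a $G$-space.  Suppose that
 $H^*(X;\Z/m)\cong\Z/m\ot H$ as rings, with grading $n$, and that $G$
 acts trivially on this ring.  Let $w$ be a weighting for $n$.  For
 $a\geq0$ put
 \[ \nu(a)=\max\{\gm\cdot n\mid\gm\in\N^s,\ \gm\cdot w\leq a\}. \]
 This function is nondecreasing, with $\nu(0)=0$ and
 $\nu(a)+\nu(a')\leq\nu(a+a')$.

 Regard $C^*(X;\Z/m)$ as an algebra in the category of functors from
 $BG$ to $\CD(\Z/m)$.  Its truncations $\tau^{\leq j}C^*(X;\Z/m)$ form
 a filtered algebra.  Indeed, the filtered objects whose $j$'th term
 has no cohomology above degree $j$ form a symmetric monoidal
 subcategory, and termwise truncation is right adjoint to its
 inclusion.  By the stated properties of $\nu$, we get another filtered
 algebra by putting
 \[ F_a(X)=\tau^{\leq\nu(a)}C^*(X;\Z/m) \]
 for $a\geq0$, and $F_a(X)=0$ for $a<0$.  Taking homotopy fixed points
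 gives a filtered algebra $F_\bullet(X)^{hG}$ over $C^*(BG;\Z/m)$.
\end{construction}

\begin{proposition}\label{prop-filtration}
 For $a\geq W$ we have $F_a(X)^{hG}=C^*(X_{hG};\Z/m)$.  There is also
 an isomorphism of algebras over $H^*(BG;\Z/m)$
 \[ H^*(\gr F(X)^{hG})\cong H^*(BG;\Z/m)\ot H, \]
 in which $v^\al$ has degree $\al\cdot n$ and weight $\al\cdot w$.
\end{proposition}
\begin{proof}
 For $\al\in\Om$ we have $\al\cdot n\leq\nu(a)$ if and only if
 $\al\cdot w\leq a$.  One direction is the definition of $\nu$, and the
 other is Definition~\ref{defn-weighting}(a).  This gives the first
 claim, and shows that the monomials of weight $a$ form a basis for
 $H^*(\gr_aF(X))$.

 By condition~(b) with $\al''=0$, these monomials all have the same
 degree.  Thus $\gr_aF(X)$ is a shift of a free $\Z/m$-module with
 trivial $G$-action, which gives the isomorphism additively.  Now
 consider the product
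 \[ \gr_aF(X)\ot\gr_{a'}F(X)\to\gr_{a+a'}F(X). \]
 If the source and target are both nonzero, then by condition~(b) they
 are concentrated in the same degree.  The map is therefore determined
 by its effect in cohomology, which is the multiplication of
 $\Z/m\ot H$.  The induced product on homotopy fixed points is the cup
 product with these coefficients, as required.
\end{proof}

\section{Eigenvalues and truncation}
\label{sec-eigen}

The cohomology of $(\Z/m)^r$ differs from that of the classifying
space of a torus by classes of degree one.  As in~\cite{ha}, we want to
set these equal to zero.  We do so by a variant of the familiar
argument that derives formality from an automorphism with suitable
eigenvalues; compare~\cites{su,ciho}.  Fix an integer $\lm\geq2$.

\begin{definition}
 Let $B$ be an algebra in $\CD(\Q)$ with an action of $\Z$, generated
 by an automorphism $\sg$.  For $q\in\Z$, let $H^j(B)_q$ be the
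 eigenspace of $\sg$ on $H^j(B)$ with eigenvalue $\lm^q$.  We call $B$
 \emph{admissible} if
 \[ H^j(B)=\bigoplus_{q\geq j/2}H^j(B)_q \]
 for all $j$.  In that case we put $B^\flat=\bigoplus_qH^{2q}(B)_q$.
 This is a subring of $H^*(B)$, and we regard it as a cdga with zero
 differential.
\end{definition}

\begin{proposition}\label{prop-flat}
 For admissible $B$ there is a map of algebras $\ep\colon B\to B^\flat$
 that induces the evident projection in cohomology.  It is natural for
 $\Z$-equivariant maps of admissible algebras.
\end{proposition}
\begin{proof}
 Let $\CO_q$ be the space of functions $\Z\to\Q$ of the form
 $n\mapsto\lm^{-qn}P(n)$, where $P$ is a polynomial.  These spaces form
 a graded commutative ring, on which $\Z$ acts by translation.  If we
 identify $\CO_q$ with $\Q[n]$, the generator acts as $\lm^{-q}T$,
 where $(TP)(n)=P(n+1)$.  The objects
 \[ B_q=(B\ot\CO_q)^{h\Z} \]
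 form an algebra $B_\bullet$ in graded objects of $\CD(\Q)$.  Forgetting
 the fixed point structure and evaluating functions at $0$ gives a map
 of algebras $\bigoplus_qB_q\to B$.

 Now $B_q$ is the fibre of an endomorphism of $B\ot\CO_q$ that acts on
 $H^j(B)_{q'}\ot\CO_q$ as $1\ot(\lm^{q'-q}T-1)$.  As $T-1$ is locally
 nilpotent, this operator is invertible when $q'\neq q$.  When $q'=q$
 it is surjective, and its kernel is $H^j(B)_q\ot1$.  Hence
 $H^j(B_q)=H^j(B)_q$, and the map $\bigoplus_qB_q\to B$ is an
 equivalence.

 Give the category of graded objects the $t$-structure in which
 $M_\bullet$ is connective if $H^j(M_q)=0$ for $j>2q$.  The connective
 objects include the unit and are closed under tensor products.  The
 map from a connective algebra to its truncation in the heart is
 therefore naturally a map of algebras~\cite{lu}*{Example 2.2.1.10}.
 By admissibility $B_\bullet$ is connective.  The heart is the ordinary
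 symmetric monoidal category of graded vector spaces, with no signs
 because all shifts are even.  The truncation of $B_\bullet$ is thus
 the ordinary graded ring with components $H^{2q}(B)_q$.  Summing over
 $q$ gives $\ep$.  Each step is natural in $B$.
\end{proof}

\section{Models for filtered algebras}
\label{sec-models}

In this section we fix a type $(k,e)$ and positive integer weights for
the generators of $H$.

\begin{definition}\label{defn-system}
 A \emph{system} over a commutative ring $S$ is a list of polynomials
 \[ g_1,\ldots,g_k,h_1,\ldots,h_l\in S[z_1,\ldots,z_l] \]
 such that each $h_j-z_j^{e_j}$ is an $S$-linear combination of
 monomials of weight strictly less than that of $z_j^{e_j}$.  A
 \emph{solution} in a commutative $S$-algebra $K$ is a common zero of
 these polynomials in $K^l$.
\end{definition}

\begin{proposition}\label{prop-model}
 Let $S$ be a commutative $\Q$-algebra, and let $R_\bullet$ be a
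 filtered algebra over $S\per$ with $R_a=0$ for $a<0$.  Suppose that
 there is a weight-preserving isomorphism of $S\per$-algebras
 \[ H^*(\gr R)\cong S\per\ot H, \]
 where each $y_j$ has degree $-1$ and each $z_j$ has degree $0$.  Then
 there is a system over $S$ with the following property.  For every
 commutative $S$-algebra $K$, it has a solution in $K$ if and only if
 there is a map $R_\infty\to K\per$ of algebras over $S\per$.
\end{proposition}

The proof is a version of the filtered model construction of Halperin
and Stasheff~\cite{hast}.

\begin{proof}
 A sequence of complexes is the same as a weight-graded complex of
 modules over $\Q[\tau]$, where $\tau$ has degree $0$ and weight $1$.
 Over $\Q$, algebras in weight-graded complexes can be rectified to
 cdgas, by~\cite{lu}*{Theorem 4.5.4.7}; the ungraded case
 is~\cite{lu}*{Proposition 7.1.4.11}.  We may therefore represent
 $R_\bullet$ by a cofibrant weight-graded cdga $R$ over $S\per[\tau]$.
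 Multiplication by $\tau$ is then injective on $R$.  The quotient
 $R/\tau$ represents $\gr R$, the quotient $R/(\tau-1)$ represents
 $R_\infty$, and $R$ is acyclic in negative weights.

 Let $\ov{M}$ be the free graded-commutative algebra over $S\per$ on
 the $y_j$, the $z_j$, and further generators $u_1,\ldots,u_l$.  Here
 $u_j$ has degree $-1$ and the same weight as $z_j^{e_j}$.  Give it
 the differential
 \[ \ov{d}y_j=0,\qquad\ov{d}z_j=0,\qquad\ov{d}u_j=z_j^{e_j}, \]
 so that $H^*(\ov{M})=S\per\ot H$.  Choose cocycles in $R/\tau$
 representing the $y_j$ and the $z_j$, and cochains that bound the
 $e_j$'th powers of the latter.  This gives a quasi-isomorphism
 $\ov{\phi}\colon\ov{M}\to R/\tau$.

 We will lift $\ov{d}$ to a differential $d$ on $M=\ov{M}[\tau]$, and
 $\ov{\phi}$ to a map $\phi\colon M\to R$ of cdgas.  Let $M^{<a}$ be
 the subalgebra generated over $S\per[\tau]$ by the generators of
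 weight less than $a$.  Suppose that the lifts have been defined on
 $M^{<a}$, and let $Z$ be the mapping cone of $M^{<a}\to R$.  For each
 weight $c$ there is a short exact sequence of complexes
 \[ 0\to Z_{c-1}\xrightarrow{\tau}Z_c\to(Z/\tau)_c\to0. \]
 The complex $Z_c$ is acyclic for $c<0$.  The complex $(Z/\tau)_c$ is
 acyclic for $c<a$, since $M^{<a}/\tau$ agrees with $\ov{M}$ in those
 weights.  By induction $Z_{a-1}$ is acyclic, so every cocycle in
 $(Z/\tau)_a$ lifts to a cocycle in $Z_a$.

 Let $v$ be a generator of weight $a$.  As all $e_j\geq2$, the element
 $\ov{d}v$ involves only generators of lower weight, so the pair
 $(\ov{d}v,\ov{\phi}v)$ is a cocycle in $(Z/\tau)_a$.  A lift is a pair
 $(x,x')\in M^{<a}\times R$ with $dx=0$ and $dx'=\phi(x)$.  We put
 $dv=x$ and $\phi(v)=x'$.  This completes the inductive step, and after
 finitely many steps we obtain $\phi\colon M\to R$.  The same exact
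 sequences show that $\phi$ is a quasi-isomorphism.

 Setting $\tau=1$ amounts to taking the colimit over weights, which is
 exact.  Thus $M'=M/(\tau-1)$ is a model for $R_\infty$.  It is
 cofibrant over $S\per$, as it is built by adjoining free generators
 one at a time.  Consequently there is a map of algebras
 $R_\infty\to K\per$ over $S\per$ if and only if there is a map of
 cdgas $M'\to K\per$ over $S\per$.

 Let $g_j$ and $h_j$ be obtained from $dy_j$ and $du_j$ in $M'$ by
 setting all odd generators equal to zero.  They have degree $0$, so
 they lie in $S[z_1,\ldots,z_l]$.  They form a system, because $du_j$
 is homogeneous in $M$ and is congruent to $z_j^{e_j}$ modulo $\tau$.
 A map of graded $S\per$-algebras $M'\to K\per$ kills all elements of
 odd degree, including the $dz_j$, and is determined by arbitrary
 images in $K$ for the $z_j$.  It commutes with the differentials
 precisely when those images are a solution of the system.
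\end{proof}

\section{Solving the equations}
\label{sec-solve}

We write $\xi$ for a list of variables $\xi_1,\ldots,\xi_r$, and $z$
for the list $z_1,\ldots,z_l$.

\begin{lemma}\label{lem-solve}
 Suppose we have a system over $\Z[\xi]$ whose members all vanish at
 $\xi=z=0$.  Let $p$ be a prime, and let $J\leq\F_p[\xi]$ be a proper
 homogeneous ideal with $\dim(\F_p[\xi]/J)<r-k$.  Then there are a
 commutative $\Z[\xi]$-algebra $O$ and a homogeneous polynomial
 $f\in\Z[\xi]$ such that
 \begin{itemize}
  \item[(a)] $O$ is torsion-free, and $p$ is not invertible in $O$;
  \item[(b)] the system has a solution in $O$;
  \item[(c)] $f$ is invertible in $O$, and its reduction modulo $p$
   lies in $J$.
 \end{itemize}
\end{lemma}
\begin{proof}
 The members of the system lie in the prime ideal
 $(\xi,z)\leq\Z[\xi,z]$.  Choose a prime $\pri\leq(\xi,z)$ that is
 minimal over them.  Then $\pri\cap\Z=0$, and $\pri$ has height at
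 most $k+l$ by Krull's theorem.  The ideal $\pri+(p)$ is contained in
 $(p,\xi,z)$, so we can choose a prime $\qri$ minimal over it.  Now
 $\qri/\pri$ has height one and $\Z[\xi,z]_\qri$ is a regular local
 ring, so $\qri$ has height at most $k+l+1$.  Its image in
 $\F_p[\xi,z]$ therefore has height at most $k+l$, and
 \[ \dim(\Z[\xi,z]/\qri)\geq(r+l)-(k+l)=r-k. \]

 Using the relations $h_j=0$ and induction on weight, we see that
 $\Z[\xi,z]/\qri$ is generated as an $\F_p[\xi]$-module by the
 monomials $z^\gm$ with $\gm_j<e_j$ for all $j$.  If $J$ mapped to zero
 in this ring, its dimension would be less than $r-k$.  So some
 homogeneous element of $J$ has a homogeneous lift $f$ that is not in
 $\qri$.

 Put $O=(\Z[\xi,z]/\pri)[f^{-1}]$.  This is a domain of characteristic
 zero, and $p$ lies in the proper ideal $\qri O$.  The images of the
 $z_j$ give a solution.
\end{proof}

\section{Equivariant cohomology}
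\label{sec-borel}

Put $G=(\Z/m)^r$.  Let $t_j\in H^1(BG;\Z/m)$ be the $j$'th projection
$G\to\Z/m$, and let $x_j\in H^2(BG;\Z)$ be its Bockstein.  We also
write $x_j$ for the image of this class with other coefficients.  For
$T\subseteq\{1,\ldots,r\}$, let $t_T$ be the product of the $t_j$ with
$j\in T$, taken in order.  By the calculation for cyclic groups and the
K\"unneth theorem, $H^*(BG;\Z/m)$ is free over
$(\Z/m)[x_1,\ldots,x_r]$ on the classes $t_T$.

\begin{theorem}\label{thm-borel}
 For each type $(k,e)$ and each $r$ there is a constant $m_0$ with the
 following property.  Let $m=p^N\geq m_0$ be a prime power, put
 $G=(\Z/m)^r$, and let $X$ be a $G$-space.  Suppose that
 $H^*(X;\Z/m)\cong\Z/m\ot H$ as rings, for some grading of $H$, and that
 $G$ acts trivially on this ring.  Then the image of
 $\F_p[x_1,\ldots,x_r]$ in $H^*(X_{hG};\F_p)$ has Krull dimension at
 least $r-k$.
\end{theorem}

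Suppose that this fails for some $(k,e)$ and $r$.  We then have
counterexamples $(G_i,X_i)$ with $m_i=p_i^{N_i}\to\infty$.  We will
extract a system from these, and then use Lemma~\ref{lem-solve} to
reach a contradiction.

The functor $U$ is unaffected if we discard a set of indices that is
not in $\CU$.  By Lemma~\ref{lem-weighting}, we may thus assume that a
single vector $w$ is a weighting for all the gradings that occur.  We
may also assume that a single $\lm\in\{2,3\}$ is coprime to all the
$m_i$.

\begin{construction}\label{cons-main}
 Define two ordinary $\Q$-algebras by
 \[ K_0=U(\Z/m_i),\qquad S=U((\Z/m_i)[\xi]). \]
 Then $K_0$ is a subring of $S$, and setting $\xi=0$ gives a retraction
 $S\to K_0$.  Next put
 \begin{align*}
  B  &= U(C^*(BG_i;\Z/m_i)\per), \\
  B' &= U((\Z/m_i)\per), \\
  A_\bullet &= U(F_\bullet(X_i)^{hG_i}\per).
 \end{align*}
 Here $B$ and $B'$ are algebras in $\CD(\Q)$, and $A_\bullet$ is a
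 filtered algebra over $B$.  As $W$ does not depend on $i$,
 Proposition~\ref{prop-filtration} gives
 \[ A_\infty=U(C^*((X_i)_{hG_i};\Z/m_i)\per). \]

 Let $\Z$ act on the based space $BG_i$ through multiplication by $\lm$
 on $G_i$, and on $(\Z/m_i)\per$ by $\bt\mapsto\lm\bt$.  This gives
 actions on $B$ and $B'$, and restriction to the basepoints gives an
 equivariant map $B\to B'$.
\end{construction}

\begin{lemma}\label{lem-admissible}
 The algebras $B$ and $B'$ are admissible.  If we identify $\xi_j$ with
 $x_j\bt^{-1}$, then $B^\flat=S\per$ and $(B')^\flat=K_0\per$, and the
 map between them is induced by the retraction $S\to K_0$.
\end{lemma}
\begin{proof}
 As $U$ commutes with cohomology and finite sums, we have
 \[ H^j(B)=\bigoplus_{|T|\equiv j\pmod{2}}S\cdot t_T\bt^{(j-|T|)/2}. \]
 The generator $\sg$ multiplies each of $t_j$, $x_j$ and $\bt$ by
 $\lm$.  It therefore fixes every polynomial in $\xi$, and so fixes
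 $S$.  On the summand indexed by $T$ it acts as $\lm^q$ with
 $q=(j+|T|)/2$.  We have $q\geq j/2$, with equality only for
 $T=\emptyset$.  The algebra $B'$ is the case $r=0$, and restriction to
 the basepoint kills each $x_j$.
\end{proof}

Proposition~\ref{prop-flat} now gives a map $\ep\colon B\to S\per$, and
we put
\[ R_\bullet=A_\bullet\ot_BS\per. \]

\begin{lemma}\label{lem-system}
 There is a system over $S$ such that
 \begin{itemize}
  \item[(a)] if it has a solution in an $S$-algebra $K$, then there is
   a map $R_\infty\to K\per$ over $S\per$;
  \item[(b)] it is represented coefficientwise by a sequence of systems
   over $\Z[\xi]$, whose members vanish at $\xi=z=0$ and involve only a
   fixed finite set of monomials in $z$.
 \end{itemize}
\end{lemma}
\begin{proof}
 For each $i$, multiply the generators of $H$ in
 Proposition~\ref{prop-filtration} by powers of $\bt$ so as to put the
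 $y_j$ in degree $-1$ and the $z_j$ in degree $0$.  This preserves the
 relations.  Their degrees and weights are now independent of $i$, so
 $H^*(\gr A)\cong H^*(B)\ot H$ as rings.  In particular $\gr A$ is a
 free $B$-module on the monomials $v^\al$.  It follows that
 $H^*(\gr R)\cong S\per\ot H$, and Proposition~\ref{prop-model} gives a
 system $(g,h)$ satisfying~(a).

 A choice of point in each $X_i$ gives a point of $(X_i)_{hG_i}$ over
 the basepoint of $BG_i$, and hence a map $A_\infty\to B'$ of algebras
 over $B$.  By the naturality of $\ep$, the composites
 \[ B\to B'\xrightarrow{\ep}K_0\per
    \qquad\text{and}\qquad
    B\xrightarrow{\ep}S\per\to K_0\per \]
 are homotopic.  We thus get a map
 $R_\infty=A_\infty\ot_BS\per\to K_0\per$ over $S\per$.  By
 Proposition~\ref{prop-model}, the system has a solution
 $\zeta\in K_0^l$, where $K_0$ is an $S$-algebra through $\xi\mapsto0$.

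 We now make two invertible changes of variables, which do not
 affect~(a).  First we regard $\zeta$ as an element of $S^l$ and
 substitute $z_j+\zeta_j$ for $z_j$.  The result is again a system, and
 its members vanish in $K_0$ at $\xi=z=0$.

 Next, choose an integer $c>0$ whose product with every coefficient
 lies in the image of $\prod_i\Z[\xi]\to S$.  Let $w_j'$ be the weight
 of $z_j$.  Substitute $c^{-w'_j}z_j$ for $z_j$, multiply $h_j$ by
 $c^{e_jw'_j}$, and multiply each $g_j$ by a large power of $c$.  The
 coefficient of $z_j^{e_j}$ in $h_j$ is still $1$, and each of its
 other coefficients has been multiplied by a positive power of $c$.
 We therefore have a system whose coefficients all lift to
 $\prod_i\Z[\xi]$.

 Choose such lifts, taking the coefficients $0$ and $1$ to themselves.
 This gives a sequence of systems over $\Z[\xi]$.  For each member, the
 sequence of values at $\xi=z=0$ represents zero in $K_0$.  We can
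 subtract these constants without changing the system represented, and
 then~(b) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-borel}]
 Let $J_i\leq\F_{p_i}[\xi]$ be the kernel of the map to
 $H^*((X_i)_{hG_i};\F_{p_i})$ that sends $\xi_j$ to $x_j$.  By
 assumption the quotient by $J_i$ has dimension less than $r-k$.  Apply
 Lemma~\ref{lem-solve} to $J_i$ and the $i$'th system in
 Lemma~\ref{lem-system}(b), to get a ring $O_i$ and a homogeneous
 polynomial $f_i$.  Put
 \[ K=U(O_i/m_i), \]
 and let $\theta\in S$ be the class of the sequence $(f_i^{N_i})$.
 Then $K$ is an $S$-algebra in which $\theta$ is invertible.

 We claim that $K\neq0$.  Otherwise, by Remark~\ref{rem-nonzero}, some
 integer $c>0$ lies in $m_iO_i$ for almost all $i$.  Choose such an
 index with $m_i>c$, and write $c=p_i^ac'$ with $c'$ coprime to $p_i$,
 so that $a<N_i$.  As $O_i$ is torsion-free we have $c'\in p_iO_i$.
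 This makes $p_i$ invertible in $O_i$, contrary to
 Lemma~\ref{lem-solve}(a).

 On the other hand, the class $f_i(x)\in H^*((X_i)_{hG_i};\Z/m_i)$
 reduces to zero modulo $p_i$.  It therefore comes from cohomology with
 coefficients in the ideal $p_i\Z/m_i$.  The $N_i$'th power of this
 ideal is zero, so $f_i(x)^{N_i}=0$.  As $f_i$ is homogeneous,
 $f_i(\xi)$ differs from $f_i(x)$ by a power of $\bt$.  Thus the
 element $\theta\in S\leq H^0(B)$ maps to zero in $H^0(A_\infty)$.
 Since $\ep$ induces the identity on $S$, the element $\theta$ also
 maps to zero under the unit $S\to H^0(R_\infty)$.

 Finally, the solutions in the rings $O_i$ together give a solution in
 $K$, because only a fixed finite set of monomials in $z$ is involved.
 By Lemma~\ref{lem-system}(a) there is an $S$-algebra map
 $H^0(R_\infty)\to K$.  So $\theta$ is both zero and invertible in the
 nonzero ring $K$, which is a contradiction.
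\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-fixed}]
 Put $\mu=|GL_b(\F_3)|$.  By Minkowski's lemma, every finite subgroup
 of $GL_b(\Z)$ maps injectively to $GL_b(\F_3)$.  Take $m_0\geq2$ as in
 Theorem~\ref{thm-borel}, and put $m_1=\mu m_0$.

 Suppose that $(\Z/m)^r$ acts on a complex $X$ of type $(k,e)$, with
 $m=p^N\geq m_1$.  The subgroup $G=\mu\cdot(\Z/m)^r$ acts trivially on
 $H^*(X;\Z)$, and is isomorphic to $(\Z/m')^r$ for a power $m'\geq m_0$
 of $p$.  As $H^*(X;\Z/m')=\Z/m'\ot H^*(X;\Z)$, we can apply
 Theorem~\ref{thm-borel}.  It shows that the Poincar\'e series of
 $H^*(X_{hG};\F_p)$ has a pole of order at least $r-k$ at $1$.

 The complex $X$ has finite dimension and finite-dimensional mod $p$
 cohomology.  By a theorem of Quillen~\cite{qu}*{Theorem 7.7}, the
 order of this pole is therefore the largest rank of an elementary
 abelian $p$-subgroup of $G$ that has a fixed point.
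\end{proof}

\section{Subgroups of bounded index}
\label{sec-groups}

It remains to pass from the absence of large homocyclic subgroups to
the existence of a large subgroup of small rank.

\begin{proposition}\label{prop-groups}
 For each prime $p$ and all $N,b\geq1$ there is a constant $C_p$ with
 the following property.  Let $G$ be a finite solvable group of
 $p$-rank at most $b$ that has no subgroup isomorphic to
 $(\Z/p^N)^{k+1}$.  Then $G$ has a subgroup of index at most $C_p$ and
 $p$-rank at most $k$.
\end{proposition}

Before giving the proof, we list the results that it uses.  Recall that
a finite $p$-group $Q$ is \emph{powerful} if $[Q,Q]\leq Q^p$ for odd
$p$, or $[Q,Q]\leq Q^4$ for $p=2$.
\begin{itemize}
 \item[(i)] A $p$-group of automorphisms of a finite abelian $p$-group
  of rank at most $b$ can be generated by a number of elements bounded
  in terms of $b$; see~\cite{ro}.
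 \item[(ii)] If a finite solvable group $\ov{G}$ has no nontrivial
  normal $p'$-subgroup, and $P$ is its largest normal $p$-subgroup, then
  $\ov{G}/P$ acts faithfully on the Frattini quotient of
  $P$~\cite{hahi}*{Lemma 1.2.5}.
 \item[(iii)] If every subgroup of a finite $p$-group can be generated
  by $\rho$ elements, then it has a powerful subgroup whose index is
  bounded in terms of $p$ and $\rho$~\cite{ddms}*{Theorem 2.13}.
 \item[(iv)] If $Q$ is powerful, then every element of $Q^{p^j}$ is a
  $p^j$'th power, and $Q^{p^j}/Q^{p^{j+1}}$ is elementary
  abelian~\cite{ddms}*{Theorem 2.7}.
 \item[(v)] If $Q$ is powerful and $x,y\in Q$ have order at most
  $p^{2N}$, then $x^{p^N}$ commutes with $y^{p^N}$.  This is a special
  case of~\cite{fe}*{Theorem 1(ii)}.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prop-groups}]
 In a finite $p$-group, a maximal abelian normal subgroup is its own
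 centraliser.  It therefore follows from~(i) that every $p$-subgroup of
 $G$ can be generated by $\rho$ elements, where $\rho$ depends only on
 $b$.

 Let $\ov{G}$ be the quotient of $G$ by its largest normal
 $p'$-subgroup.  Then $G$ and $\ov{G}$ have isomorphic Sylow
 $p$-subgroups.  By~(ii), the largest normal $p$-subgroup $P$ of
 $\ov{G}$ has index at most $|GL_\rho(\F_p)|$.  Choose a powerful
 subgroup $Q\leq P$ as in~(iii), and put $Q'=Q^{p^{2N-1}}$.  By~(iv),
 the index of $Q'$ in $Q$ is at most $p^{\rho(2N-1)}$.  The preimage of
 $Q'$ in $G$ thus has index bounded in terms of $p$, $N$ and $b$, and
 its Sylow $p$-subgroups are isomorphic to $Q'$.

 Suppose that $Q'$ contains an elementary abelian subgroup with basis
 $c_0,\ldots,c_k$.  By~(iv) we can write $c_j=d_j^{p^{2N-1}}$, where
 $d_j\in Q$ has order $p^{2N}$.  By~(v) the elements $d_j^{p^N}$
 commute, so they define a homomorphism $(\Z/p^N)^{k+1}\to Q$.  This
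 takes the standard basis of the $p$-torsion subgroup to
 $c_0,\ldots,c_k$, so it is injective.  As $Q$ is isomorphic to a
 subgroup of $G$, this contradicts the hypothesis.  Hence $Q'$ has
 $p$-rank at most $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-index}]
 Let $G$ be a finite solvable group acting freely on a complex $X$ of
 type $(k,e)$.  After passing to a subgroup of index at most
 $\mu=|GL_b(\F_3)|$, we may assume that $G$ acts trivially on
 $H_*(X;\Z)$.

 Browder~\cite{br} proved that if a finite group $V$ acts freely on a
 connected finite-dimensional complex $X$, then $|V|$ divides the
 product over $j\geq1$ of the exponents of the groups
 $H^{j+1}(V;H_j(X;\Z))$.  Take $V\leq G$ to be an elementary abelian
 $p$-group.  Each of these groups is then killed by $p$, and fewer than
 $b$ of them are nonzero.  So $G$ has rank less than $b$.

 Now take $m_1$ as in Theorem~\ref{thm-fixed}, with $r=k+1$.  As the
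 action is free, $G$ has no subgroup $(\Z/m)^{k+1}$ for which $m$ is a
 prime power and $m\geq m_1$.  In particular, its $p$-rank is at most
 $k$ for every prime $p\geq m_1$.  For each prime $p<m_1$, let $N$ be
 least with $p^N\geq m_1$.  Proposition~\ref{prop-groups} gives a
 subgroup $G_p$ of index at most $C_p$ and $p$-rank at most $k$.  The
 intersection of the $G_p$ has rank at most $k$, so we can take
 $C=\mu\prod_{p<m_1}C_p$.
\end{proof}

\end{document}
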